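# Cyclic Codes on Multilevel and Pauli Channels: Exact Information Rates and the Hashing Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study deterministic algebraic codes on channels whose input is a vector of $\ell$ bits. This covers $2^\ell$-ary signaling, multiple access with binary inputs, and Pauli noise on qubits. We determine the asymptotic information rate, on every such channel, of every additive code whose permutation group is transitive and has growing stabilizer orbits. All linear cyclic codes of prime length qualify. The formula characterizes the codes in this class that achieve capacity universally. It shows that linear cyclic stabilizer codes of prime length attain the hashing bound on the depolarizing channel, that those of Fermat length attain it on every Pauli channel, and that no stabilizer code in the class exceeds it. Achievability means an equivocation of $o(n)$ bits, so that $o(n)$ further checks give vanishing block error probability.

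## I. Introduction

Random linear codes achieve the uniform-input capacity of channels with $2^\ell$ inputs, and random stabilizer codes achieve the hashing bound of Pauli channels. Which of the classical algebraic codes do the same is an open problem.

For erasures, symmetry decides the question. Kudekar et al. [2] treated doubly transitive codes, and Kumar, Calderbank and Pfister [3] weakened the hypothesis to growing stabilizer orbits. Erasure performance can be transferred to other channels [4], [5], but only at rates bounded away from capacity.

The results that reach capacity on other channels use the recursive structure of Reed–Muller (RM) codes [6], [7], or a similar nesting property [8]. For larger alphabets they also restrict the channel. The theorems in [9], [10] require a highly symmetric channel. The closest work to ours is that of Abdelhadi, Sandon, Abbe and Urbanke [11], who find the rate region of RM codes for two users with correlated additive noise and apply it to Pauli channels.

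Here we settle the problem for alphabets of size $2^\ell$ under the symmetry hypothesis of [3]. We assume no nesting, no double transitivity, and nothing about the channel.

The form of our rate constraints follows the analysis of compute-and-forward by Hern and Narayanan [1]. When two levels use the same linear code, adding one vector to both leaves their modulo-two sum unchanged. They handle such events by conditioning on the sum, which leads to an additional rate constraint for random codes. Our proof has a similar conditioning, on the sum of the transmitted codeword and a second codeword drawn from the posterior. It shows that constraints of their type are the only ones that a symmetric code obeys.

Several tools are borrowed. The decomposition of polynomials into nearly Gaussian pieces follows De and Servedio [12] and Herry, Malicet and Poly [13]; see also [14]. The last step of Lemma 8 is the usual relative entropy proof of uniqueness in matrix scaling. Posterior samples and generic noise levels are standard devices in the statistical mechanics of inference.

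Section II describes the channels and codes, and Section III states the main lemma. The rates are derived in Section IV and compared on an example in Section V. Section VI lists what remains open. The main lemma is proved in the Appendix.

We write $\mathbb A=\mathbb F_2^\ell$. Dimensions are over $\mathbb F_2$, and rates are in bits per symbol. In the main text, sequences are underlined, and $\underline Y_{\sim k}$ omits position $k$. The coset of $X$ modulo a subspace $V$ is $X+V$.

## II. Problem Description

### A. Channel Model

The input $X\in\mathbb A$ produces the output
$$Y=(X+Z,\,S),$$
where $Z\in\mathbb A$, and the pair $(Z,S)$ is independent of $X$ and i.i.d. over channel uses. Any memoryless channel takes this form when a uniform coset known to the receiver is used, as in [1]. In that case $Z$ is the transmitted symbol and $S$ is the physical output. Additive noise needs no coset.

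For a subspace $V\subseteq\mathbb A$ and uniform $X$, define
$$I_V=I(X;Y\mid X+V)=\dim V-H(Z\mid Z+V,S).$$

### B. Codes with Growing Orbits

A code is a subspace $\mathcal C\subseteq\mathbb A^n$, and $\underline X$ is a uniform codeword. Define
$$R_V=\tfrac1n\dim(\mathcal C\cap V^n).$$
The rate is $R_{\mathbb A}$ and the capacity is $I_{\mathbb A}$.

A code sequence with $n\to\infty$ has *growing orbits* if each code is invariant under a transitive group $G$ of coordinate permutations, and the smallest orbit of the stabilizer $G_1$ on $\{2,\dots,n\}$ tends to infinity.

An $\mathbb F_q$-linear cyclic code of odd length, with $q=2^\ell$, is invariant under the multiplier $k\mapsto qk$. Such codes therefore have growing orbits whenever the least prime factor of $n$ grows. Generalized RM codes and extended primitive narrow-sense BCH codes also qualify.

We call a sequence *decodable* if $H(\underline X\mid\underline Y)=o(n)$. By Markov's inequality, the receiver can then form a list of size $2^{o(n)}$ that contains $\underline X$ with probability tending to one. Adding $o(n)$ random parity checks makes the block error probability vanish. The converse follows from Fano's inequality.

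## III. Proposed Approach

Suppose for now that there is no state $S$, and that the law $\mu$ of $Z$ has full support and a nowhere vanishing Fourier transform. The noise at *level* $t\in[0,1]$ has law
$$\mu_t=e^{-t}\mu+(1-e^{-t})\,\mathrm{uniform}.$$
Limits in the next lemma are taken along any fixed nonprincipal ultrafilter.

*Lemma 1:* Let the codes have growing orbits. In every open subinterval of $(0,1)$ there are levels $t_n$, and there is a subspace $V$, such that the posterior of $X_1$ given $\underline Y_{\sim1}$ converges in probability to the uniform law on $X_1+V$.

*Proof:* We outline the argument here and give it in full in the Appendix.

At a generic level, the posterior is a function of countably many asymptotically Gaussian statistics $\alpha$ of the noise. Let $z$ and $z'$ be the noise vectors implied by the transmitted codeword and by a posterior sample. Adding the same perturbation to both preserves $z+z'$ and translates $\alpha$ and $\alpha'$ together. After a summability estimate, this determines the law of $(\alpha,z_1)$ given $(\alpha'-\alpha,\,z_1+z_1')$.

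Exchanging the two codewords negates $\alpha'-\alpha$ and, in characteristic two, preserves the difference of $z_1$ and $z_1'$. This forces the posterior to be even in $\alpha$. Equality of the mixed derivatives of the log-likelihood then shows that it does not depend on $\alpha$ at all. ∎

## IV. Achievable Information Rates

### A. Information Rate for a Given Channel

*Theorem 1:* For every code sequence with growing orbits and every channel,
$$\frac1nH(\underline X\mid\underline Y)=\max_{V\subseteq\mathbb A}\,(R_V-I_V)+o(1).\tag{1}$$
If $\limsup R_V<I_V$ for all $V\ne0$, the symbol error probability of the unmodified codes tends to zero.

*Proof:* Write $\overline X=\underline X+V^n$. Then
$$H(\underline X\mid\underline Y)=H(\overline X\mid\underline Y)+nR_V-I(\underline X;\underline Y\mid\overline X).\tag{2}$$
The mutual information is at most $nI_V$, which gives the lower bound in (1).

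For the upper bound, we first reduce to the setting of Section III. Quantizing $S$ can only increase the equivocation, and a fine quantization hardly changes the $I_V$. A finite state can be written as extra noise bits at which every codeword is zero. This leaves the maximum in (1) unchanged, because $I_V$ increases with $V$. Finally, by coupling, both sides of (1) are continuous in $\mu$, uniformly in $n$. We may therefore assume the conditions of Section III and work at arbitrarily small levels.

If the upper bound fails along a subsequence, choose an ultrafilter containing that subsequence. Apply Lemma 1 in more separated intervals than there are subspaces. This gives levels $t<t'$, a fixed distance apart or more, with the same $V$.

Work at level $t$. Let $\mathcal T$ contain each position independently with probability $\epsilon=1-e^{t-t'}$. Replacing the outputs in $\mathcal T$ by uniform symbols produces level $t'$. Hence $\mathbb E H(\overline X\mid\underline Y_{\mathcal T^c})=o(n)$. The chain rule and memorylessness give
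$$\epsilon I(\underline X;\underline Y\mid\overline X)\ge\mathbb E\,I(\underline X;\underline Y_{\mathcal T}\mid\underline Y_{\mathcal T^c},\overline X)\ge\mathbb E\sum_{k\in\mathcal T}I(X_k;Y_k\mid\underline Y_{\sim k})-o(n).$$
By Lemma 1 and transitivity, the right side is $\epsilon nI_V-o(n)$. Substitution in (2) proves (1).

Under the strict inequalities, the codes remain decodable when a small fraction $\epsilon$ of the outputs is erased. Thus $\epsilon nI(X_1;Y_1\mid\underline Y_{\sim1})=o(n)$. Since $I_V>0$ for every line $V$, distinct inputs have distinct output laws. The posterior of $X_1$ must therefore approach a point mass. ∎

If every level uses the same binary code of rate $R$, then $R_V=R\dim V$. The threshold is $\min_{V\ne0}I_V/\dim V$. For $\ell=2$, these are the four constraints that [1] derives for random codes.

More generally, let $\ell$ users employ nested binary codes with a common group, such as RM or extended BCH codes, of rates $R_1\le\dots\le R_\ell$. Put $R_0=0$. Their exact region on any multiple access channel is
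$$\sum_{j=1}^\ell(R_j-R_{j-1})\dim\big(V\cap\operatorname{span}(e_j,\dots,e_\ell)\big)\le I_V\quad\text{for all }V.$$

### B. Universally Achievable Rate

A sequence of limiting rate $R<\ell$ is *universal* if it is decodable on every channel with $I_{\mathbb A}>R$.

*Theorem 2:* Let the codes have growing orbits and limiting rate $R<\ell$.

(a) They are universal if and only if $R_V\to\max(0,R-\operatorname{codim}V)$ for every $V$.

(b) If they are $\mathbb F_{2^\ell}$-linear, they are decodable whenever $I_{\mathbb A}>R$ and the law of $(Z,S)$ is invariant under multiplication of $Z$ by nonzero scalars.

*Proof:* For (a), sufficiency follows from (1) and $I_{\mathbb A}\le\operatorname{codim}V+I_V$. The stated limit is always a lower bound on $\liminf R_V$. For necessity, consider the channel that always reveals $X+V$ and reveals $X$ with probability $\epsilon$. It has $I_V=\epsilon\dim V$ and $I_{\mathbb A}=\operatorname{codim}V+I_V$. Let $I_V$ decrease to $\max(0,R-\operatorname{codim}V)$.

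For (b), the function $V\mapsto R_V-I_V$ is supermodular, so it has a largest maximizer. That subspace is invariant under scalars, and is therefore $0$ or $\mathbb A$. ∎

### C. Pauli Channels

A stabilizer code of rate $R$ is a symplectically self-orthogonal code $\mathcal S\subseteq(\mathbb F_2^2)^n$ of dimension $n(1-R)$. It is *linear* if $\mathcal S$ is $\mathbb F_4$-linear [15]. A Pauli channel applies an error $Z\in\mathbb F_2^2$, and its hashing bound is $h=1-H(Z)$. The coherent information of the maximally mixed code state is [16]
$$I_c=nR-H(\underline Z\mid\underline Z+\mathcal S^\perp)+H(\underline Z\mid\underline Z+\mathcal S).$$
Some stabilizer codes exceed the hashing bound [16].

*Theorem 3:* Let a sequence of stabilizer codes have growing orbits and limiting rate $R$.

(a) On every Pauli channel, $I_c\le n\max(0,h)+o(n)$.

(b) Suppose that the codes are linear, the channel is depolarizing, and $0<R<h$. Then adjoining $o(n)$ stabilizer generators makes the logical error probability vanish.

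(c) Linear cyclic stabilizer codes of lengths $n=2^{2^m}+1$ have growing orbits and exist at every limiting rate. For all of them, the conclusion of (b) holds on every Pauli channel with $0<R<h$.

*Proof:* Each line $V$ is its own symplectic complement, so $R_V(\mathcal S^\perp)=R+R_V(\mathcal S)+o(1)$. Let $x$ be the maximum of $R_V(\mathcal S)-I_V$ over the three lines. Theorem 1 gives
$$I_c/n=R-\max(0,\,R+x,\,R-h)+\max(0,\,x,\,-R-h)+o(1).$$
According to which term attains the last maximum, this is at most $h$, $0$ or $-R$, up to $o(1)$. This proves (a).

In (b), Theorem 2(b) shows that $\mathcal S^\perp$ is decodable. The syndrome thus confines the error to a list of size $2^{o(n)}$ with high probability. Extend $\mathcal S$ by $s$ random independent commuting generators. A given element of $\mathcal S^\perp\setminus\mathcal S$ commutes with all of them with probability at most $2^{-s}$. A suitable $s=o(n)$ therefore identifies the error modulo $\mathcal S$.

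In (c), the order of $2$ modulo every divisor of $n$ greater than one is $2^{m+1}$. Each nonzero orbit of multiplication by $2$ thus splits into two orbits of multiplication by $4$, of size $2^m$. Also, $-1$ is a power of $4$ modulo $n$.

A linear cyclic code with spectral support $\mathcal D$ is self-orthogonal exactly when $\mathcal D\cap(-2\mathcal D)=\emptyset$. Here this means $\mathcal D\cap2\mathcal D=\emptyset$. Choosing at most one orbit from each pair gives every limiting rate. The binary subcode has dimension $|\mathcal D\cap2\mathcal D|=0$, so $R_V(\mathcal S)=0$ for every line. Hence $\mathcal S^\perp$, which has rate $1+R$, is universal by Theorem 2(a). ∎

## V. Comparison of Three Quaternary Codes

Consider three sequences that carry one bit per quaternary symbol. In each, $R_V$ is the same for all three lines.

Identical binary codes on two levels have $R_V=1/2$.

For generalized RM codes over $\mathbb F_4$, $R_V$ is the fraction of monomials that meet the degree bound both before and after squaring. Squaring exchanges the exponents $1$ and $2$, so the two degrees have correlation $4/5$. The central limit theorem gives $R_V\to\frac14+\frac1{2\pi}\arcsin\frac45$.

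Quadratic residue codes over $\mathbb F_4$ of prime length $n\equiv\pm3\pmod 8$ have $R_V\to0$, since $2$ is a nonresidue.

Suppose that one bit is received cleanly and the other is flipped with probability $p<1/2$. Theorem 1 gives the following thresholds.

| Code | $R_V$ on lines | Threshold in $p$ |
|---|---|---|
| Identical binary codes | $0.5$ | $0.110$ |
| Generalized RM over $\mathbb F_4$ | $0.398$ | $0.147$ |
| Quadratic residue over $\mathbb F_4$ | $0$ | $0.5$ |

Thus linearity over the larger field does not ensure that capacity is achieved. Of these sequences, only the last is universal.

## VI. Concluding Remarks

For codes with growing orbits, the numbers $R_V$ determine the information rate on every channel with $2^\ell$ inputs. They yield exact multiple access regions, a test for universality, and cyclic stabilizer codes that attain the hashing bound.

The proof gives no rate of convergence and no efficient decoder. We do not prove vanishing block error probability without the $o(n)$ additional checks. Odd characteristic also remains open, because Lemma 8 uses $c=-c$.

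## Appendix: Proof of Lemma 1

### A. Additional Notation

Every function, site, permutation and level below is a sequence indexed by the code. Limits in $n$ follow the ultrafilter and precede all other limits. Constants $C$ do not depend on $n$. We write $g\approx g'$ if $\|g-g'\|_2\to0$, and we identify such functions. The $L^2$-bounded sequences then form a Hilbert space.

Fix a level, and let $z$ be the noise vector. A function is *observable* if it depends only on $z+\mathcal C$. Let $K$ and $\operatorname{Cov}$ denote expectation and covariance given $z+\mathcal C$. Let $F$ be the natural logarithm of the probability of this coset.

An index $i=(k,a)$ consists of a site $k$ and a label $a\in\mathbb A\setminus\{0\}$. Let $\chi_{k,a}$ be an orthonormal basis of the mean-zero functions of $z_k$, chosen identically at all sites. With $\mathbb E_k$ averaging over $z_k$, put
$$\partial_ig=\mathbb E_k[\chi_ig],\qquad\nabla g=(\partial_ig)_i,\qquad N=\sum_i\partial_i^*\partial_i.$$
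The operator $N$ multiplies each homogeneous part by its degree. For $p=\sum_Bp_B\chi_B$, where $B$ runs over sets of indices at distinct sites, put $\partial_p=\sum_Bp_B\partial_B$ and $p\diamond g=\partial_p^*g$.

Functions may be vector valued, and a *field* has one component for each index $i$. We use three regularity classes.

- A *polynomial* has bounded norm and bounded degree. By hypercontractivity, all its moments are bounded.
- A function is *stable* if it is a limit of polynomials.
- A function is *smooth* if the norms of its homogeneous parts decay exponentially, uniformly in $n$.

Let $\mathcal O$ be the closure of the smooth observables.

Let $\tau_i$ translate $z_k$ by $a$, and define
$$D_i=\tau_i-1,\qquad r_i=\frac{\mu_t(z_k+a)}{\mu_t(z_k)},\qquad\lambda_i=Kr_i=e^{D_iF},\qquad\Sigma=\big(\operatorname{Cov}(r_i,r_{i'})\big)_{i,i'}.$$
The $r_i$ and $\lambda_i$ are bounded above and away from zero. Summing over a coset gives
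$$K(r_i\tau_ig)=\lambda_i\tau_iKg,\qquad\lambda_iD_iKg=K(r_iD_ig)+\operatorname{Cov}(r_i,g).\tag{3}$$

The Fourier transform of $\mu_t$ does not vanish, so the $r_i-1$ at a site span its mean-zero functions. Hence some linear combination $d_i$ of the $D_{i'}$ at site $k$ satisfies $\mathbb E_kd_i=\partial_i$. The operator $d_p=\sum_Bp_Bd_B$ preserves observables.

Let $c$ stand for products of bounded single-site functions at the sites being differentiated. Expanding one site at a time gives
$$\partial_i(fg)=f\partial_ig+g\partial_if+\sum c\,\partial_{i'}f\,\partial_{i''}g,\tag{4}$$
$$O_qf=qf+\sum_{B,B'\ne\emptyset}c\,\partial_Bq\,\partial_{B'}f\qquad(O_q=\partial_q^*\text{ or }d_q^*).\tag{5}$$
Here $i,i',i''$ have the same site, and $B,B'$ have the same sites. For a polynomial $p$, the operators $\partial_p$, $d_p$, their adjoints, and multiplication by $p$ have norms on degree $m$ that grow polynomially in $m$. Identities involving them therefore extend from polynomials to smooth functions.

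For a field $w$, put $\check w_i=\tau_iw_i$ and $\operatorname{div}w=\sum_iD_i^*w_i=\sum_i(r_i\check w_i-w_i)$. Let $\|w\|_*^2=\langle w,(1+N)w\rangle$. For observable fields,
$$\operatorname{Cov}(\operatorname{div}w,\operatorname{div}w')=\check w^T\Sigma\check w',\qquad\|\operatorname{div}w\|\le C\|w\|_*\le C'\|\check w\|_*.\tag{6}$$
The inequalities hold for all fields. They follow from Cauchy–Schwarz, since every monomial of $D_i^*w_i$ involves the site of $i$.

For homogeneous $g$ of degree $d\ge1$, let $a(g)$ be the field whose components at site $k$ do not depend on $z_k$ and satisfy
$$\sum_{i\text{ at }k}(r_i-1)a_i=(g-\mathbb E_kg)/d.$$
It equals $\nabla g/d$ times a fixed block diagonal matrix, and $\operatorname{div}a(g)=g$.

### B. Polynomials of Bounded Degree

In these definitions, $p$ and $q$ range over homogeneous polynomials of positive degree. A homogeneous polynomial of positive degree is *primitive* if it is orthogonal to every $\chi_i$ and every $p\diamond q$. A vector-valued stable function $b$ is *flat* if $\partial_pb\approx0$, degree by degree, for every $p$.

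Thus the coefficient tensor of a primitive has vanishing entries, and has vanishing operator norm under every nontrivial split of its indices. A flat function has vanishing operator norm under every split that separates some polynomial indices from its value index.

Products and the operators above expand into finitely many *diagrams*. These are products of coefficient tensors with some site indices identified, each shared index being summed or left free. Distinctness conditions are removed by inclusion–exclusion. By Cauchy–Schwarz, the norm of a diagram is at most the product of the norms of its tensors. It tends to zero in each of the following cases.

- **R1.** A primitive shares an index, but is not summed entirely and exclusively against one other tensor.
- **R2.** A flat tensor shares a polynomial index with a tensor that does not carry its value index.
- **R3.** In a diagram with two tensors, the value index of a flat tensor is summed against the other tensor, but some polynomial index of the flat tensor is not.

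For R1 and R2, suppose first that the shared index is free or occurs in three or more tensors. Fix its value, use the uniformly small norm of the corresponding slice, and apply Cauchy–Schwarz. In the remaining cases, and in R3, contract the two tensors first and use the small operator norm.

These rules also give two ways of preserving flatness. If $f$ is flat, so is the family $(c\,\partial_Bf)_B$. If a field $b$ is flat and $\max_i\|b_i\|\to0$, we may apply to each $b_i$ a bounded operator acting at the site of $i$.

*Lemma 2:* Let $v,v'$ be primitive and $g,g'$ be polynomials.

(a) The field $\nabla v$ is flat, and
$$vg\approx v\diamond g+\partial_vg,\qquad d_vg\approx\partial_vg\approx\frac{\nabla v\cdot\nabla g}{\deg v},\qquad\partial_vv'\approx\langle v,v'\rangle,$$
$$\partial_v(g\diamond g')\approx\partial_vg\diamond g'+g\diamond\partial_vg'.$$

(b) In the limit, primitives are jointly Gaussian and independent of any finitely many $z_k$. Every polynomial is a limit of polynomials in primitives and the $\chi_i$.

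(c) If $b$ is a flat polynomial field and $\phi$ is a smooth observable field, then $b\cdot\phi\approx(Kb)\cdot\phi$.

*Proof:* R1 removes every diagram other than those displayed in (a). These identities give the Gaussian moment recursion and identify $\diamond$-monomials with Hermite monomials. The spanning statement follows by induction on degree, from the definition of a primitive. For (c), R3 gives $b\cdot\phi\approx\sum_i\partial_{b_i}\phi_i\approx\sum_id_{b_i}\phi_i$, which is observable. ∎

### C. Choice of the Noise Level

Choose $\pi_j\in G$ with $\pi_j(1)=j$, and write $g_j=g^{\pi_j}$ for $g$ with its variables permuted. Give matrices with $n$ rows the squared norm $\lim\mathbb E\|J\|_{HS}^2/n$.

A matrix is *tame* if it is a limit of matrices with bounded operator norm. Equivalently, it is the limit of the matrices obtained by clipping its singular values at $\Lambda\to\infty$. A stable function is *tame* if each homogeneous part $g$ has a tame Jacobian $(\partial_ig_j)_{j,i}$ for every choice of the $\pi_j$.

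A *sitewise map* applies the same linear map between mean-zero spaces at every site. It preserves primitivity and flatness. On each degree it is a multiple of a Markov operator, so it also preserves tameness.

Averaging over additional noise gives a sitewise map $T$ from level $t+\delta$ to level $t$. It preserves observables and is invertible on polynomials. Since $\mu_{t+\delta}\ge e^{-\delta}\mu_t$, it satisfies $\|Tg\|^2\le\langle g,e^{-\delta N}g\rangle$.

We identify polynomials at different levels by $b_{t+\delta}=T^*b_t$. Define
$$E_b(t)=\|K_tb_t\|^2,\qquad b^\delta=TK_{t+\delta}b_{t+\delta}.$$
The function $b^\delta$ is a smooth observable at level $t$. We have $\langle b^\delta,b_t\rangle=E_b(t+\delta)\ge\langle b^\delta,e^{\delta N}b^\delta\rangle$, and hence
$$\|b^\delta-K_tb_t\|^2+\delta\langle b^\delta,Nb^\delta\rangle\le E_b(t)-E_b(t+\delta).\tag{7}$$
In particular, $E_b$ is nonincreasing. Each homogeneous part of $K_tb_t$ ranges over a totally bounded set as $t$ varies, uniformly in $n$.

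Start with the functions of $z_1$. Close their span, at all levels, under the following operations:

- $\diamond$-products and sitewise maps;
- passage from $g$ to the smallest closed space of primitives on which it depends;
- passage from $g$ to the homogeneous parts of $Kg$;
- passage from $g$ to the homogeneous parts of $\operatorname{div}w$, where $w$ is a homogeneous part of $Ka(g)$.

By total boundedness, the resulting closed space $\mathcal W$ is separable. It is also invariant under $G_1$.

Every polynomial in $\mathcal W$ has a totally bounded $G_1$-orbit, since separated sets of growing size would give an uncountable separated set in the limit. It follows that $\max_{k\ne1,a}\|\partial_{k,a}g\|\to0$. Otherwise, growing orbits would give a single polynomial unboundedly many influential sites. By Lemma 2, $\mathcal W$ is therefore the $L^2$ space of $z_1$ and at most countably many independent Gaussian primitives.

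Fix a countable family of homogeneous polynomials in $\mathcal W$ with dense span. Include the $\chi_{1,a}$, and dense subsets of the tame polynomials and of the tame primitives in each degree. For each member $g$, include finitely many fields whose span contains $a(g)$ and $(r_ia_i(g))_i$ at every level.

Call $t$ *generic* if every member $b$ of this family satisfies
$$|E_b(t)-E_b(t')|\le C_b|t-t'|\quad\text{for all }t'\in[0,1].\tag{8}$$
By the Hardy–Littlewood maximal inequality, (8) fails on a set of measure $O(1/C_b)$. Every interval of fixed positive length thus contains a generic level. The increments of $E_b$ are semidefinite quadratic forms in $b$, so (8) passes to finite linear combinations.

Fix a generic $t$. By (7), $b^\delta\to Kb$, and $\|b^\delta\|_*$ and $\|Kb\|_*$ are bounded. Together with (3), this gives
$$K\mathcal W=\mathcal W\cap\mathcal O,\qquad\mathbb E\|\Sigma\|_{HS}^2\le Cn.\tag{9}$$

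### D. The Gaussian Variables at One Site

*Lemma 3:* Let $H$ be the closed span of the tame primitives in $\mathcal W$.

(a) The tame functions in $\mathcal W$ form the space $\mathcal H=L^2(\sigma(H,z_1))$.

(b) If $v,v'\in H$ and $\pi\in G$ has $\pi(1)\ne1$, then $\langle v,v'^{\pi}\rangle\to0$.

(c) $K\mathcal H\subseteq\mathcal H$.

*Proof:* (a) By (4), products of tame polynomials in $\mathcal W$ are tame. The last term in (4) is negligible apart from a block diagonal matrix. Hence $\mathcal H$ consists of tame functions.

Contractions also preserve tameness. Let $\tilde z$ be an independent copy of $z$, and let $y$ take each coordinate from $z$ or $\tilde z$ by a fair coin. For $g$ homogeneous of degree $d$,
$$\partial_p\nabla g=2^{d-1}\,\mathbb E[p(\tilde z)\nabla g(y)\mid z].$$
Thus the new Jacobian arises from the old one by multiplication by a diagonal matrix with bounded moments, followed by averaging.

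Now induct on the degree of a tame $g\in\mathcal W$. All its contractions lie in $\mathcal H$. Therefore $g$ is an element of $\mathcal H$ plus a primitive, and that primitive is tame.

(b) We may take $v,v'$ homogeneous of the same degree. Suppose the inner product has magnitude $\epsilon>0$. Growing orbits and total boundedness give a set $\mathcal L$ of sites, with $|\mathcal L|\to\infty$, such that $v$ has inner product at least $\epsilon/2$ in magnitude with some image of $v'$ rooted at each site of $\mathcal L$.

Choose a sufficiently fine finite net $v'^{(1)},\dots,v'^{(m)}$ in the $G_1$-orbit of $v'$. For every $\sigma\in G$,
$$\sum_{s\le m}\sum_{j\in\sigma\mathcal L}\langle v^\sigma,v'^{(s)}_j\rangle^2\ge|\mathcal L|\epsilon^2/16.$$
Express these inner products through gradients. Split each Jacobian into a part of operator norm at most $\Lambda$ and an error of norm $\eta$. Averaging over $\sigma$ bounds the left side by $Cm(\Lambda^2+|\mathcal L|\eta^2)$. This is a contradiction for small $\eta$.

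(c) It suffices to treat a tame $g$ in the countable family. Write $\mathbf g=(g_j)_j$. We first show that observable projections $\Pi$ with expected rank at most $Cn/\Lambda^2$ satisfy
$$\tfrac1n\mathbb E|\Pi(\mathbf g-K\mathbf g)|^2\to0\qquad(\Lambda\to\infty).\tag{10}$$

Write $z=z^-+u$, where $z^-$ has level $t-\delta$ and $u$ is independent additional noise. Because the Fourier transform does not vanish, a sitewise image $\mathbf o(u)$ of $\mathbf g$ satisfies $\mathbb E[\mathbf o\mid z]=\mathbf g$. Given $z$, the coordinates of $u$ are independent. The Efron–Stein inequality and tameness give
$$\tfrac1n\mathbb E|\Pi(\mathbf o-\mathbf g)|^2\le\tfrac{C_\delta}n\mathbb E\|\Pi\nabla\mathbf o\|_{HS}^2\to0.$$
Let $K'$ condition on $(z+\mathcal C,u)$. Both $\Pi$ and $\mathbf o$ are then known, so the same limit holds with $K'\mathbf g$ in place of $\mathbf o$. Also $\|K'g-K_{t-\delta}g_{t-\delta}\|=O(\sqrt\delta)$. By (8), $\|K'g-Kg\|^2=\|K'g\|^2-\|Kg\|^2\to0$ as $\delta\to0$. This proves (10).

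Let $Q$ be the orthogonal projection onto the complement of the tame matrices. Then $QJ=\lim_\Lambda\mathbf 1[JJ^T>\Lambda^2]J$, because the part of $J$ above $\Lambda$ has expected nuclear norm $O(n/\Lambda)$.

Put $J=(D_iKg_j)$ and $J^\delta=(D_ig_j^\delta)$. These are bounded in norm by (7). Take $\Pi=\mathbf 1[J^\delta J^{\delta T}>\Lambda^2]$. By Cauchy–Schwarz,
$$|\langle\operatorname{Cov}(\mathbf g,r),\Pi J^\delta\rangle|^2\le\tfrac1n\mathbb E|\Pi(\mathbf g-K\mathbf g)|^2\cdot\mathbb E\big[(Dg^\delta)^T\Sigma\,Dg^\delta\big].$$
For fixed $\delta$, the last factor is bounded by (6), so the product tends to zero. The matrix $(K(r_iD_ig_j))$ is tame. Hence (3) gives $\langle J\lambda,QJ^\delta\rangle=0$, where $\lambda=\operatorname{diag}(\lambda_i)$.

As $\delta\to0$, $J^\delta$ converges weakly to the stable part $J^s$ of $J$. The projection $Q$ commutes with $\rho^N$ for $0<\rho<1$, and with multiplication by $\lambda$, since these self-adjoint operators preserve tameness. The $\lambda_i$ are bounded and stable by (9), so multiplication by $\lambda$ also preserves stability. We obtain $\langle(QJ^s)\lambda,QJ^s\rangle=0$, and $J^s$ is tame.

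The derivatives $D_i$ and $\partial_i$ differ by bounded invertible single-site matrices. Therefore every homogeneous part of $Kg$ is tame. ∎

### E. Covariances as Bilinear Forms

*Lemma 4:* If a flat polynomial field $b$ satisfies (8), then $Kb$ is flat.

*Proof:* Let $p$ be primitive. By Lemma 2(a) and (7), the fields $\partial_pb^\delta$ lie in $\mathcal O$ and are bounded in norm. Their weak limit $\partial_pKb$ therefore lies in $\mathcal O$. For a smooth observable field $\phi$, Lemma 2(a) and (c) give
$$\langle\partial_pKb,\phi\rangle=\mathbb E[p\,(Kb)\cdot\phi]-\langle Kb,\partial_p\phi\rangle=\langle b,p\phi-\partial_p\phi\rangle=\langle\partial_pb,\phi\rangle=0.$$
Thus $\partial_pKb=0$. The same argument with $D_i^*\phi=r_i\tau_i\phi-\phi$ gives $D_iKb=0$. Lemma 2(b) now gives flatness. ∎

Let $\Sigma_L$ be $\Sigma$ with its eigenvalues clipped at $L$, and put $A_L=\lambda^{-1}\Sigma_L\lambda^{-1}$.

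*Lemma 5:* Let $v,v'\in H$ be homogeneous and in the span of the countable family. Put $b_i=r_ia_i(v)$ and $b_i'=r_ia_i(v')$. As $L\to\infty$, the form $(Kb)^TA_L(Kb')$ converges in $L^1$ to $\operatorname{Cov}(v,v')$ plus a constant.

*Proof:* Put $w=Ka(v)$, so that $\check w=\lambda^{-1}Kb$ by (3). By (7) and Mazur's lemma, convex combinations of the fields $w^\delta=a(v)^\delta$ converge in $\|\cdot\|_*$, and their $L^2$ limit is $w$. By (6), their divergences converge to some $\xi$, which lies in $\mathcal W$ by construction.

We claim that $\xi$ is a sum of primitives. The field $w$ is flat by Lemma 4, and its components have vanishing norm. The divergence of each homogeneous part can thus be written as $\sum_i\chi_i\tilde w_i$, where $\tilde w$ has both properties and $\tilde w_i$ does not depend on its own site. This sum is orthogonal to each $\chi_i$. Its inner product with $p\diamond q$ is $\langle\partial_q\tilde w,\nabla p\rangle+\langle\partial_p\tilde w,\nabla q\rangle=0$, which proves the claim.

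For smooth observable $g$, we have $\langle\xi,g\rangle=\langle w,Dg\rangle=\langle a(v),Dg\rangle=\langle v,g\rangle$. Hence $\zeta=\xi-v$ is orthogonal to $\mathcal O$. For any primitive $p\in\mathcal W$,
$$\mathbb E[\zeta pg]=\langle\partial_p\zeta,g\rangle+\langle\zeta,\partial_pg\rangle=\langle\zeta,p\rangle\,\mathbb Eg.$$
By (9), $K\zeta=0$ and $K(\zeta p)$ is constant. With $\xi'$ defined in the same way, $\operatorname{Cov}(\xi,\xi')-\operatorname{Cov}(v,v')$ is therefore constant.

It remains to control the clipping. Fix $\delta$. By (3), $\check w_i^\delta=T[K(r_ia_i)/\lambda_i]$, with the bracket evaluated at level $t+\delta$. Form the matrix whose rows are the $n$ permuted copies of this field. Replace the tame matrix formed from $a$ by its clipped version. The result is observable and has operator norm $O(\Lambda)$. Since $T$ is smoothing, the mean square error of its rows in $\|\cdot\|_*$ tends to zero as $\Lambda\to\infty$.

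By (9), $\mathbb E\operatorname{tr}(\Sigma-\Sigma_L)\le Cn/L$. Averaging over rows and applying (6) to the error gives
$$\mathbb E\big[\check w^{\delta T}(\Sigma-\Sigma_L)\check w^\delta\big]\to0\qquad(L\to\infty).$$
The same holds for convex combinations. Since $0\preceq\Sigma_L\preceq\Sigma$, (6) makes the passage to $w$ uniform in $L$. Thus $\check w^T\Sigma_L\check w'\to\operatorname{Cov}(\xi,\xi')$ in $L^1$. ∎

Let $A$ be any $G$-equivariant matrix function with bounded operator norm. For $0<\rho<1$, the matrix $A^\rho=\rho^NA$ is an average of $A$ under independent resampling of sites. Define
$$\Theta(u,X)=\mathbb E\sum_iu_i\langle\partial_iA^\rho,X\rangle_{HS}.$$
Bessel's inequality in the resampled coordinates gives $|\nabla\rho^Ng|\le C_\rho\|g\|_\infty$ pointwise. With $\|\cdot\|_1$ the nuclear norm, it follows that
$$|\Theta(u,X)|\le C_{\rho,A}\,\mathbb E\big[|u|\,\|X\|_1\big].\tag{11}$$

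*Lemma 6:* Let $\psi\in\mathcal H$ be a polynomial of mean zero. Let $X=\sum_\beta f_\beta\otimes f'_\beta$, where $(f_\beta)_\beta$ and $(f'_\beta)_\beta$ are flat polynomial families of fields.

(a) For a polynomial field $u$, $\mathbb E[u\cdot\nabla\langle A^\rho,X\rangle_{HS}]=\Theta(u,X)+o(1)$.

(b) If $\mathbb E\|X\|_{HS}^2\to0$, then $\mathbb E[\psi\langle A,X\rangle_{HS}]\to0$.

Now let $f$ be a flat smooth field and $b$ a flat polynomial field.

(c) If $A$ is observable and $Kf=0$ exactly, then $\mathbb E[\psi f^TAb]\to0$.

(d) If $\psi,f,b$ are homogeneous with degrees summing to $e$, then $\mathbb E[\psi f^TA^\rho b]=\rho^e\,\mathbb E[\psi f^TAb]+o(1)$.

*Proof:* (a) Apply (4), and in its last term move the derivative off $A^\rho$. The error is $\mathbb E\langle A^\rho,\sum_i\tilde u_i\partial_iX\rangle_{HS}$ for some polynomial field $\tilde u$. Expand $\partial_iX$ by (4). In every term, attach $\tilde u$ to a differentiated factor. That factor is then negligible by R2, and the other is bounded in $L^2$. The expected nuclear norm tends to zero.

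(b) Apply (a) with $u=\nabla N^{-1}\psi$, so that the left side becomes $\mathbb E[\psi\langle A^\rho,X\rangle_{HS}]$. By equivariance, $\Theta(u,X)=\frac1n\sum_j\Theta(u_j,X_j)$. Clip the tame matrix with rows $u_j$ at $\Lambda$. By (11), the error vanishes as $\Lambda\to\infty$. After clipping, the average is at most
$$\Lambda\Big(\tfrac1n\mathbb E\|\nabla A^\rho\|^2\Big)^{1/2}\big(\mathbb E\|X\|_{HS}^2\big)^{1/2}\to0.$$
The quantity $\mathbb E[\psi\langle A^\rho,X\rangle_{HS}]$ is a polynomial of bounded degree in $\rho$, so it also vanishes at $\rho=1$.

(c), (d) Put $q=\psi b$. For either choice of $O$ in (5), we claim that
$$\sum_{i,i'}\mathbb E\big[A_{i'i}\,O_{q_i}f_{i'}\big]=\mathbb E[\psi f^TAb]+o(1).\tag{12}$$
By smoothness we may take $f$ to be a polynomial. Expand $\partial_B(\psi b)$ by (4). In a term where $\psi$ is differentiated, attach it to $\partial_{B'}f$. By R2, the term has vanishing nuclear norm. The remaining correction is $\psi$ times $\sum c\,\partial_{B'}f\otimes\partial_Bb$. Its factors are flat, and its Hilbert–Schmidt norm vanishes by R2. Part (b) now proves (12).

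Since $d_{q_i}$ preserves observables, the left side of (12) is zero in case (c) when $O=d^*$. For (d), take $O=\partial^*$. Flatness gives $q\approx\psi\diamond b$, and by (5) this replacement has a negligible effect. Then $q_i\diamond f$ is homogeneous of degree $e$. Apply (12) to both $A$ and $A^\rho$. ∎

### F. A Summability Estimate

By Gram–Schmidt, choose a homogeneous orthonormal basis $(\alpha_a)$ of $H$ in the span of the countable family. From here on, the subscripts $a,b$ on $\alpha$ number this basis. Let $\kappa_a=\deg\alpha_a$ and $\Gamma_{ab}=\operatorname{Cov}(\alpha_a,\alpha_b)$. By Lemma 3, $\Gamma_{ab}\in\mathcal H$.

*Lemma 7:* $\sum_{a,b}\operatorname{Var}\Gamma_{ab}<\infty$.

*Proof:* We first remove $K$ from the form in Lemma 5. Choose a generic $t'\in[t-2\delta,t-\delta]$. For a field $b$ as in that lemma, put $f=b-T^*K_{t'}b_{t'}$. This field is smooth, is flat by Lemma 4, and satisfies $K_tf=0$ exactly. Moreover,
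$$\|f-(b-K_tb)\|^2\le E_b(t')-E_b(t)\to0\qquad(\delta\to0).$$
Apply Lemma 6(c) to each argument in turn. It shows that $(Kb)^TA_L(Kb')$ and $b^TA_Lb'$ have the same projection onto the mean-zero part of $\mathcal H$.

Put $e_a=\nabla\alpha_a/\sqrt{\kappa_a}$, so that $e_a\cdot e_b\approx\delta_{ab}$. For the pair $(\alpha_a,\alpha_b)$, the second form equals $e_a^TAe_b/\sqrt{\kappa_a\kappa_b}$. Here $A$ is $A_L$ multiplied on both sides by bounded block diagonal matrices. By (9), $\mathbb E\|A\|_{HS}^2\le Cn$ with $C$ independent of $L$.

For any finite collection of polynomials $\psi_{ab}\in\mathcal H$, we claim that in the limit
$$\Big|\sum_{a,b}\mathbb E\big[(N\psi_{ab})\,e_a^TA^\rho e_b\big]\Big|^2\le\tfrac1n\mathbb E\|\nabla A^\rho\|^2\cdot\sum_{a,b}\langle\psi_{ab},N\psi_{ab}\rangle.\tag{13}$$
By Lemma 6(a) and equivariance, the sum on the left is $\frac1n\mathbb E\langle\nabla A^\rho,\sum_j\Xi_j\rangle$, where
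$$\Xi_j=\sum_{a,b}\nabla\psi_{ab,j}\otimes e_{a,j}\otimes e_{b,j}.$$
Clip at $\Lambda$ the Jacobians supplying the first two factors. Clipping does not increase row norms, so (11) makes the error vanish as $\Lambda\to\infty$. In the same limit, $\frac1n\sum_j\mathbb E\|\Xi_j\|^2$ tends to $\sum_{a,b}\langle\psi_{ab},N\psi_{ab}\rangle$. By Cauchy–Schwarz, it remains to show that the cross terms total $o(n)$ for fixed $\Lambda$.

These terms have the form $\sum_{j\ne l}\mathbb E[M_{jl}M'_{jl}M''_{jl}]$, with one Gram matrix for each tensor factor. The matrices $M$ and $M'$ have bounded operator norm. The entries of $M''$ are polynomials, and $\max_{j\ne l}\|M''_{jl}\|\to0$ by Lemmas 2(a) and 3(b).

Clipping is a contraction in the Hilbert–Schmidt norm, so $\mathbb E\|\nabla M\|^2=O(n)$. The part of $M$ above degree $m$ thus has squared norm $O(n/m)$. Also $\sum_{j,l}\mathbb E[M_{jl}'^2M_{jl}''^2]=O(n)$, because the rows and columns of $M'$ are bounded and the $e_b$ have bounded fourth moments. This part of $M$ therefore contributes $O(n/\sqrt m)$. The part of degree at most $m$ contributes $o(n)$, by Cauchy–Schwarz and hypercontractivity. This proves (13).

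Let $Z_{ab}^{m}$ be the degree-$m$ part of the projection of $e_a^TAe_b$ onto $\mathcal H$, for $m\ge1$. Put $e=m+\kappa_a+\kappa_b-2$. Let $\beta_k$ be the normalized squared norm of the degree-$k$ part of $A$. By Lemma 6(d) and duality, (13) gives
$$\sum_{a,b,m}m\rho^{2e}\|Z_{ab}^m\|^2\le\sum_kk\rho^{2k}\beta_k.$$
Integrate over $(0,1)$ against $2\,d\rho/\rho$. Since $m/e\ge1/(\kappa_a\kappa_b)$,
$$\sum_{a,b,m}\frac{\|Z_{ab}^m\|^2}{\kappa_a\kappa_b}\le\sum_k\beta_k\le C.$$
Let $L\to\infty$, and apply Lemma 5 and Fatou's lemma. ∎

### G. Conditioning on the Sum of Two Codewords

We now work in the limit space $\mathcal H$, whose points are $\omega=(\alpha,z_1)$. By Lemma 3, $K$ acts there as conditional expectation onto a $\sigma$-field $\mathcal Y$.

*Lemma 8:* On $\mathcal H$, the operator $K$ commutes with $(\alpha,z_1)\mapsto(-\alpha,z_1)$.

*Proof:* If $\phi\in\mathcal W$ is a smooth observable and $p\in H$ is primitive, the series $\sum_ms^m\partial_p^m\phi/m!$ converges in $L^2$ to a translate of $\phi$. Each term lies in $\mathcal O$. By (9), $\mathcal Y$ is therefore invariant under translations of $\alpha$ by elements of $H$. It is also invariant under translations of $z_1$. If $L_h$ is the density of the law of $\omega+h$, invariance gives
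$$K\big(L_h\,g(\cdot-h)\big)=KL_h\cdot(Kg)(\cdot-h).\tag{14}$$

Put $m_a=K\alpha_a$. Differentiating (14) gives $\partial m_a/\partial\alpha_b=\delta_{ab}-\Gamma_{ab}$. Let $\bar\Gamma=\mathbb E\Gamma$ and $\tilde m=m-(I-\bar\Gamma)\alpha$. By Bessel's inequality applied to the finitely many $K\chi_i$ at site $1$, we have $\sum_a\|\mathbb E[m_a\mid z_1]\|^2<\infty$. Lemma 7 and the Gaussian Poincaré inequality then give $\mathbb E|\tilde m|^2<\infty$.

The derivative of $\tilde m$ is symmetric, so Hermite expansion gives $\tilde m=\nabla_\alpha U$ for some $U\in L^2$. Since $\mathbb E[m_am_b]=\mathbb E[\alpha_am_b]$, we also have $\bar\Gamma-\bar\Gamma^2=\mathbb E[\tilde m\tilde m^T]$, which has finite trace. We may thus change the basis of $H$ so that $\bar\Gamma$ is diagonal, with entries $s_a\in[0,1]$.

Integrating (14) along translations of $\alpha$ gives, for finitely supported $h$,
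$$\log KL_h=U(\omega)-U(\omega-h)+\tfrac12\sum_a(1-s_a)\big(\alpha_a^2-(\alpha_a-h_a)^2\big).\tag{15}$$
For $i$ at site $1$, (14) also gives $\nabla_\alpha\log\lambda_i=m-\tau_im$. After adding a function of $z_1$ to $U$, (15) therefore holds for translations of $z_1$ as well.

Let $\omega,\omega'$ be conditionally independent copies given $\mathcal Y$. Define
$$\Delta=\alpha'-\alpha,\qquad c=z_1+z_1'.$$
Adding $h$ to both copies preserves $(\Delta,c)$. By (14), it multiplies their joint law by $L_h(\omega)L_h(\omega')/KL_h$. By (15), the law of $\omega$ given $(\Delta,c)$ thus transforms under finitely supported translations exactly as does
$$\mu_t(z_1)\,\mu_t(z_1+c)\,e^{U(\alpha,z_1)}\,P_\Delta(d\alpha),\qquad P_\Delta=\bigotimes_a\mathcal N\Big(\frac{-\Delta_a}{1+s_a},\frac1{1+s_a}\Big).\tag{16}$$

Given $(\Delta,c,z_1)$, every finite marginal of $\alpha$ consequently has Fisher information at most $\mathbb E[|\nabla_\alpha U|^2\mid\Delta,c,z_1]$ relative to the corresponding marginal of $P_\Delta$. For product Gaussian measures with variances at most one, relative entropy is at most half the relative Fisher information [17]. These relative entropies are therefore bounded, and the conditional law is absolutely continuous with respect to $P_\Delta$.

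Its density relative to (16) is invariant under all finitely supported translations. By Kolmogorov's zero–one law, that density is a positive constant $\gamma(\Delta,c)$.

Exchanging the copies shows that $(\Delta,c)$ and $(-\Delta,c)$ have the same law. Let $P$ be the law of $(\alpha,z_1,\Delta,c)$, and let $\bar P$ be the law of $(-\alpha,z_1,-\Delta,c)$. By (16),
$$\log\frac{dP}{d\bar P}=U(\alpha,z_1)-U(-\alpha,z_1)+\log\frac{\gamma(\Delta,c)}{\gamma(-\Delta,c)}.$$
The difference involving $U$ is integrable and has mean zero. A log-likelihood ratio has an integrable negative part, so the last term does too. Its law is symmetric, so it is integrable with mean zero.

The relative entropy of $P$ from $\bar P$ is therefore zero. Hence $P=\bar P$, and the lemma follows from $\langle g,Kg'\rangle=\mathbb E[g(\omega)g'(\omega')]$. ∎

### H. The Extrinsic Posterior

For each index $i$ at site $1$, the function $\partial_iF=\mathbb E_1d_iF$ is a linear combination of averages of the $\log\lambda_{i'}$ at that site. It lies in $\mathcal H$, does not depend on $z_1$, and is even in $\alpha$ by Lemma 8. We show that it is constant.

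Suppose that the degree-$m$ parts $g^x$ of the functions $\partial_{1,x}F$ are not all zero, for some $m\ge1$. By evenness, each of their $\diamond$-monomials contains at least two primitives. Let $d<m$ be the largest degree of a primitive that occurs. Choose $v\in H$ of degree $d$ with $\sum_x\|\partial_vg^x\|^2>0$.

Mixed derivatives of $F$ commute, so $\partial_{k,y}g_j^x=\partial_{j,x}g_k^y$. For every $j$, this gives
$$(m-d)\sum_x\|\partial_vg^x\|^2=\sum_{k\ne j}\sum_{x,y}\|\partial_{v_j}\partial_{j,x}g_k^y\|^2.$$
Average over $j$, choose a site $k$ attaining at least the average, and move it to site $1$. For some choice of the $\pi_j$, we obtain
$$\lim\sum_{j\ne1}\sum_{x,y}\|\partial_{v_j}\partial_{j,x}g^y\|^2>0.\tag{17}$$

The map $g\mapsto(\partial_{v_j}\partial_{j,x}g)_{j\ne1,x}$ is bounded on polynomials of degree $m$. Consider a $\diamond$-monomial in primitives from $H$ of degree at most $d$. Its gradient is asymptotically a sum of terms $\nabla p\diamond q$, where $p$ is one factor and $q$ is the product of the others.

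We have $\partial_{v_j}\partial_{j,x}p=0$ by degree. We also have $\|\partial_{v_j}q\|\to0$ uniformly over $j\ne1$, by Lemmas 2(a) and 3(b). The product rule of Lemma 2(a) therefore bounds the squared norm of the image of this term by $o(1)\sum_{j,x}\|\partial_{j,x}p\|^2=o(1)$. Each $g^y$ lies in the closed span of such monomials, which contradicts (17).

Finally, define the probability vector
$$f(x)\propto\sum_{c\in\mathcal C:\,c_1=x}\ \prod_{k\ne1}\mu_t(z_k+c_k).$$
The posterior of $X_1$ given $\underline Y_{\sim1}$ is $f(\cdot+X_1)$. As a function of $z_1$, $e^F$ is proportional to $\mu_t*f$. Since the $\partial_{1,x}F$ are asymptotically constant, $\mu_t*f$ converges in probability to a deterministic vector. Convolution with $\mu_t$ is invertible, so $f$ converges to a deterministic $f_*$.

Draw $X_1'$ from this posterior. It is exchangeable with $X_1$ given $\underline Y_{\sim1}$, so the posterior also approaches $f_*(\cdot+X_1')$. The sum $X_1+X_1'$ has limiting law $f_*$. Hence $f_*$ is invariant under translation by every point of its support. That support is a subspace $V$, and $f_*$ is uniform on it. ∎
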